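\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\mrk}{\mathsf{minrk}}
\newcommand{\mr}{\mathsf{mr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\adj}{\mathrm{adj}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title{\bf The Asymptotic Minrank of Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{minrank} of a graph over a field is the least rank of a matrix that has a nonzero diagonal and vanishes on all non-edges. It is the length of the best linear index code for the graph, and is at most the clique cover number. For dense random graphs the two quantities are known to have the same order (Golovnev, Regev and Weinstein; Alon, Balla, Gishboliner, Mond and Mousset).

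We prove that they are asymptotically equal. For constant $p$, with high probability and over all fields simultaneously, the minrank of $G(n,p)$ is $(1+o(1))\,n/\log_{1/p}n$ in the directed model and $(1+o(1))\,n/(2\log_{1/p}n)$ in the undirected model. This answers a question of Alon et al.

We also treat the range $1-p=d/n$ with $\omega(1)\le d\le n^{o(1)}$, where even the order of magnitude was left open. There the minrank is $(1+o(1))\,d/(2\ln d)$ for undirected graphs, and we determine it to within a factor of $2+o(1)$ for directed graphs.
\end{abstract}

\section{Introduction}

A server holds symbols $x_1,\dots,x_n$ from a field $\F$. Client $i$ wants $x_i$, and already knows $x_j$ for every arc $(i,j)$ of a directed graph $G$. The \emph{index coding} problem~\cite{BK98,BBJK06} asks for the shortest broadcast that satisfies all clients. One solution is to partition $G$ into cliques and send the sum of the symbols in each clique, which takes $\chi(\bar G)$ symbols. Bar-Yossef et al.~\cite{BBJK06} showed that the optimal length of a \emph{linear} code is the \emph{minrank} $\mrk_\F(G)$, a parameter that goes back to Haemers~\cite{Hae79}. In particular, $\mrk_\F(G)\le\chi(\bar G)$.

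Write $\cG_{n,p}$ for the random directed graph and $\cG^-_{n,p}$ for the random undirected graph. Their typical minrank was asked for by Lubetzky and Stav~\cite{LS07} and, over the reals, by Knuth~\cite{Knu94}. For constant $p$, the early lower bounds were of order $\sqrt n$~\cite{LS07,HL12}. Golovnev, Regev and Weinstein~\cite{GRW16} found the correct order $n/\log n$ over fields of polynomial size, by proving the bound $\Omega(n\log(1/p)/\log(n|\F|/p))$. Alon, Balla, Gishboliner, Mond and Mousset~\cite{ABGMM20} removed the dependence on the field. They showed that for $p\ge 1/n$, with high probability,
\[
\mrk_\F(\cG^-_{n,p})\ge\frac{n\log(1/p)}{80\log n}\;,
\]
and observed that, up to the constant, this extends to directed graphs and to all fields at once. To our knowledge these are the best previous bounds. (Recently, Chen and Zhang~\cite{CZ26} showed that a related parameter, the inertia bound, also has order $n/\log n$.) For $p=1/2$ there remains a factor of $40$ between the lower bound and clique covering, and Alon et al.\ asked:

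\begin{quote}
\emph{Is the real minrank of $G=\cG^-_{n,1/2}$ equal to $(1+o(1))\,\chi(\bar G)=(1+o(1))\frac{n}{2\log_2 n}$?}
\end{quote}

\noindent We show that it is. The same is true over every field, and for directed graphs.

\begin{theorem}[Main theorem, informal]\label{thm:informal}
For constant $0<p<1$, with high probability, every field $\F$ satisfies
\[
\mrk_\F(\cG_{n,p})=(1+o(1))\frac{n\log(1/p)}{\log n}
\qquad\text{and}\qquad
\mrk_\F(\cG^-_{n,p})=(1+o(1))\frac{n\log(1/p)}{2\log n}\;.
\]
\end{theorem}

Corollary~\ref{cor:main} is the full statement, and allows $p$ to depend on $n$. It includes the range $\omega(1)\le n(1-p)\le n^{o(1)}$, in which both \cite{GRW16} and \cite{ABGMM20} leave an unbounded gap between the upper and lower bounds. The $\log n$ in their denominators should be replaced by $\log(n(1-p))$.

\subsection{Connections to coding and geometry, and remaining gaps}

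\paragraph{Linear index codes.}
By Theorem~\ref{thm:informal}, no scalar linear code saves a constant fraction over clique covering on a random graph of constant density, even if the field is chosen after seeing the graph.

\paragraph{Geometric representations.}
An orthogonal representation of $G$ assigns nonzero real vectors to the vertices so that non-adjacent vertices get orthogonal vectors. Its least dimension lies between $\mrk_\R(G)$ and $\chi(\bar G)$. For $\cG^-_{n,1/2}$ it is therefore $(1+o(1))\,n/(2\log_2n)$, which is the asymptotic answer to Knuth's problem. Similarly, the least dimension in which $G$ is a subgraph of a unit distance graph lies between $\mrk_\R(\bar G)-2$ and $\chi(G)$~\cite{ABGMM20}. For $\cG^-_{n,d/n}$ with $d\to\infty$ and $d=o(n)$, it is therefore $(1+o(1))\,d/(2\ln d)$.

\paragraph{What is not settled here.}
For \emph{directed} graphs with $p\to1$, our bounds differ by a factor of $2+o(1)$. We do not determine the constant when $p$ is polynomially small, and we prove nothing about nonlinear index codes.

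\subsection{Proof overview of Theorem~\ref{thm:informal}}

Suppose we wish to rule out rank $k=n/L$. A fixed matrix with $s$ nonzero entries represents $\cG_{n,p}$ with probability about $p^s$. The method of~\cite{GRW16}, on which we build, passes to a submatrix that has a row basis and a column basis with $O(s/L)$ nonzero entries. These bases determine the submatrix, so a union bound over $n^{O(s/L)}$ objects suffices. For the right constant we need a union bound over $n^{(1+o(1))s/L}$ objects. This budget is used up by the \emph{positions} of the nonzero entries in \emph{one} basis. The second basis and the values of all entries must come almost for free.

Our first idea is that the rows are cheap to describe once their span is known, provided that we delete a few columns. For example, split the coordinates into $k+1$ blocks, and consider the vectors that are constant on blocks and whose block values sum to zero. Each coordinate lies in $k$ minimal supports, namely the unions of two blocks, so naming a row is expensive. After one block is deleted, each coordinate lies in just one minimal support. Lemma~\ref{lem:cuts} shows that a suitable random deletion has a similar effect on every matrix. Its proof is inspired by the minimal fragment arguments of~\cite{ALWZ21,PP24}. A different, global bound on the number of light codewords after deletion is due to Khanna, Putterman and Sudan~\cite{KPS24}.

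The second idea handles the values. As in~\cite{ABGMM20}, we count zero patterns of polynomials, following R\'onyai, Babai and Ganapathy~\cite{RBG01} and Nelson~\cite{Nel18}. The polynomials are determinants of high degree, so a direct count loses a power of $n$ for each variable. We arrange that the degree is high only in the variables of a small set $T$ of columns, which we call the \emph{core}. To this end we replace the rows by new ones that are computed from the core. The new rows fit the graph only approximately, but this is enough.

When $p$ is close to $1$ we use a different argument. By matroid intersection, a single light set of indices can serve as both a row basis and a column basis. In an undirected graph the two bases then share their positions. Double sampling~\cite{VC71} lets us count zero patterns only on a sparse set of entries, which replaces $\log n$ by $\log(n(1-p))$.

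\section{Preliminaries}

Logarithms are natural unless a base is shown. In $\cG_{n,p}$ each arc, and in $\cG^-_{n,p}$ each edge, is present independently with probability $p$. There are no loops, and an undirected edge counts as two opposite arcs. A clique has both arcs between any two of its vertices, and $\chi(\bar G)$ is the least number of cliques that partition the vertices. Throughout, $\beta=\log(1/p)$, and $n$ is large. Implied constants may depend on fixed parameters such as $\eps$ and $\delta$.

\begin{definition}[Minrank]
A matrix $M\in\F^{n\times n}$ \emph{represents} a graph $G$ on $[n]$ if its diagonal entries are nonzero and each of its other nonzero entries lies on an arc of $G$. The least rank of such a matrix is $\mrk_\F(G)$. We write $\mr(G)$ for the minimum of $\mrk_\F(G)$ over all fields.
\end{definition}

We write $M[I,J]$ for the submatrix with rows $I$ and columns $J$, and use a dot for the set of all rows or all columns. We shall use the standard estimates
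\[
\sum_{j\le x}\binom Nj\le\Big(\frac{eN}{x}\Big)^x\quad(0<x\le N),
\qquad
\binom{N+D}{N}\le\Big(e\Big(1+\frac Dx\Big)\Big)^x\quad(x\ge N,\ x>0).
\]

The \emph{norm} of an integer polynomial is the sum of the absolute values of its coefficients. It is submultiplicative. The next lemma is Nelson's version~\cite{Nel18} of the argument of~\cite{RBG01}, restated for two groups of variables.

\begin{lemma}[Counting over all fields]\label{lem:poly}
Let $g_1,\dots,g_m$ be integer polynomials of norm at most $K$, with degree at most $D_1$ in a group of $N_1$ variables and degree at most $D_2$ in the remaining $N_2$ variables. Suppose that for each $a$ there is a point $\theta_a$, over some field, such that $g_a(\theta_a)\ne0$ and $g_b(\theta_a)=0$ for all $b>a$. Then
\[
\sqrt m\le\binom{N_1+D_1}{N_1}\binom{N_2+D_2}{N_2}\log_2(12K)\;.
\]
\end{lemma}

\begin{proof}
The $2^m$ subset sums of the $g_a$ are distinct. Indeed, given two different subsets, let $a$ be the first index on which they differ. The difference of their sums takes the value $\pm g_a(\theta_a)\neq0$ at $\theta_a$. Let $N$ be the product of the two binomial coefficients, which is the number of available monomials. Then $2^m\le(3mK)^N$. Since $\log_2m\le2\sqrt m$, we get $m\le N\sqrt m\,(2+\log_2(3K))$.
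\end{proof}

\section{The Minrank of a Random Graph}\label{sec:main}

We begin with $p$ bounded away from $1$. Until Section~\ref{sec:dense}, let $L=L(n)$ tend to infinity with $L\le n$, fix $0<\eps<1/4$, and put
\[
k=\frac nL,\qquad \tau=L^{-1/4},\qquad \lambda=\tau^2,\qquad \rho=\frac1{(1-2\eps)L}\le\frac2L\;.
\]

Let $M$ be a matrix with $n$ columns. For $T\subseteq[n]$, let $\rk(T)$ be the rank of the columns in $T$, and let $\cl(T)$ be the set of indices of all columns in their span. A \emph{cut} of $T$ is a set $P$ such that
\[
\rk(T\setminus P)=\rk(T)-1\qquad\text{and}\qquad P=\cl(T)\setminus\cl(T\setminus P)\;.
\]
Thus a cut consists of the columns of $\cl(T)$ that lie off some hyperplane spanned by columns of $T$.

The first lemma chooses the core $T$. The columns outside $\cl(T)$ are the ones we delete. With $z=1$, the lemma says that few small cuts pass through any given column. Other values of $z$ say that $T$ meets these cuts as a random set of density $\tau$ would.

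\begin{lemma}[Few cuts through each column]\label{lem:cuts}
If $\rk(M)\le k$, there is a random set $T\subseteq[n]$ such that $|\cl(T)|\ge(1-\tau)n$ with probability $1-o(1)$, and for all $i\in[n]$, $A\subseteq[n]$ and $z>0$,
\begin{equation}\label{eq:cuts}
\E\sum_{P\ni i}e^{-\lambda|P|}\,\frac{z^{|P\cap T\cap A|}}{(1-\tau+\tau z)^{|P\cap A|}}\le1\;,
\end{equation}
where the sum is over cuts of $T$.
\end{lemma}

\begin{proof}
Choose $T$ with probability $\mu(T)$ proportional to the weight
\[
e^{\lambda|\cl(T)|}\,\tau^{|T|}(1-\tau)^{|\cl(T)\setminus T|}\;.
\]
The sets that contain a fixed column basis have total weight at least $e^{\lambda n}\tau^k$. The sets with a given closure $Y$ have total weight at most $e^{\lambda|Y|}$. Each closure is spanned by at most $k$ columns, so there are at most $(eL)^k$ closures. Hence
\[
\Pr[\,|\cl(T)|<(1-\tau)n\,]\le(eL/\tau)^ke^{-\lambda\tau n}=\exp\big(O(k\log L)-kL^{1/4}\big)=o(1)\;.
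\]

Now let $P\ni i$ be a cut of $T$, and put $T'=T\setminus P$ and $C=T\cap P$. Then $P=\cl(T'\cup\{i\})\setminus\cl(T')$, so $P$ is determined by $T'$ and $i$. In particular, $(T,P)\mapsto(T',C)$ is injective. Since $\cl(T)$ is the disjoint union of $\cl(T')$ and $P$,
\[
\mu(T)=\mu(T')\,e^{\lambda|P|}\,\tau^{|C|}(1-\tau)^{|P\setminus C|}\;.
\]
The left side of~\eqref{eq:cuts} is therefore at most
\[
\sum_{T'}\mu(T')\sum_{C\subseteq P}\tau^{|C|}(1-\tau)^{|P\setminus C|}\frac{z^{|C\cap A|}}{(1-\tau+\tau z)^{|P\cap A|}}\;,
\]
with $P$ the set determined by $T'$ and $i$. Each inner sum equals $1$ by the binomial theorem.
\end{proof}

Next we need short names for the vectors that will replace the rows. Say that $T$ \emph{determines} a subspace $W\subseteq\F^n$ if no nonzero vector of $W$ vanishes on $T$. Given such $T$ and $W$, and a set $U\subseteq[n]$, order $T$ by listing first $T\cap U$ and then $T\setminus U$, each increasingly. Take a matrix whose rows span $W$, and select a column basis $J(W,U)\subseteq T$ greedily in this order. This is the lexicographically first column basis inside $T$. It is also the set of indices that occur as the first nonzero coordinate, within $T$, of a vector of $W$.

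For $j\in J(W,U)$, let $x(W,U,j)$ be the unique vector of $W$ that equals $1$ at $j$ and $0$ on the rest of $J(W,U)$. These vectors are the rows of a reduced echelon form. Their names survive passing to a subspace.

\begin{lemma}[Echelon rows are inherited]\label{lem:inherit}
If $x=x(W,U,j)$ lies in a subspace $W^*\subseteq W$, then $j\in J(W^*,U)$ and $x=x(W^*,U,j)$.
\end{lemma}

\begin{proof}
The columns of $T$ that precede $j$ are spanned by the basis columns that precede $j$. So $j$ is the first nonzero coordinate of $x$ within $T$, and $j\in J(W^*,U)$. The description by first nonzero coordinates also gives $J(W^*,U)\subseteq J(W,U)$. Hence $x$ vanishes on $J(W^*,U)\setminus\{j\}$.
\end{proof}

Let $\mathbf U=(U_1,U_2,\dots)$ be a list of independent, uniformly random subsets of $[n]$. For a graph $G$, let $A_i$ be the set of $j\ne i$ such that $(i,j)$ is not an arc. We now show that almost every row can be replaced by an echelon row that is mostly zero on $A_i$ and that appears early in the list. The proof combines an Occam's razor argument~\cite{BEHW87} with the device of naming a sample by its place in a shared random list (see, e.g., \cite{HJMR10}).

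\begin{lemma}[Rows with short names]\label{lem:rows}
Let $\mr(G)\le k$. There are a field $\F$, a subspace $W\subseteq\F^n$ of dimension at most $k$, and a set $T$ that determines $W$, such that the following holds with probability at least $1/2$ over $\mathbf U$. For at least $(1-\eps)n$ vertices $i$ there is a vector $x_i=x(W,U_{a_i},j_i)$ whose support $P_i$ contains $i$ and satisfies
\begin{equation}\label{eq:rows}
|P_i\cap T|,\ \ |P_i\cap A_i|,\ \ \tfrac12\log a_i\ \le\ 3\tau(|P_i|+L)\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ represent $G$ and have rank at most $k$. Row $i$ vanishes on $A_i$ but not at $i$, so $i\notin\cl(A_i)$. For each $i$, consider the sum in~\eqref{eq:cuts} for $(A,z)=([n],2)$ and for $(A,z)=(A_i,1/2)$. Call $i$ \emph{good} if $i\in\cl(T)$ and both sums are at most $L$. By Lemma~\ref{lem:cuts} and Markov's inequality, we can fix $T$ so that at least $(1-\tau-4/L)n$ vertices are good. Let $W$ be the row space of $M$ after the columns outside $\cl(T)$ are set to zero. Then $T$ determines $W$.

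Write $J=J(W,U)$. For $l\in\cl(T)$, coordinate $l$ of $x(W,U,j)$ is the coefficient of column $j$ when column $l$ is expanded in the basis $J$. So the support of $x(W,U,j)$ is $\cl(T)\setminus\cl(J\setminus\{j\})$, which is a cut of $T$. As $J\cap U$ spans the columns in $T\cap U$, we have:
\begin{itemize}
\item[$(*)$] If $i\in\cl(T)\setminus\cl(T\cap U)$, then some $x(W,U,j)$ is nonzero at $i$ and zero on $T\cap U$.
\end{itemize}

Fix a good vertex $i$. The first sum shows that every cut $P\ni i$ has $2^{|P\cap T|}\le Le^{(\lambda+\tau)|P|}$, whence
\begin{equation}\label{eq:core}
|P\cap T|\le3\tau(|P|+L)\;.
\end{equation}
Let $U$ be a uniformly random subset of $[n]$. Say that a cut $P\ni i$ \emph{survives} if $P\cap T$ is disjoint from $U\cap A_i$. This has probability $2^{-|P\cap T\cap A_i|}$. Since $(1-\tau/2)^{-1}\ge e^{\tau/2}$, the second sum gives
\[
\E_U\sum_{P\text{ survives}}e^{-\lambda|P|+\tau|P\cap A_i|/2}\le L\;.
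\]
Call $U$ \emph{typical} if the sum under the expectation is at most $2L$. This happens with probability at least $1/2$, and then every surviving cut satisfies
\begin{equation}\label{eq:viol}
|P\cap A_i|\le2\tau|P|+\frac{2\log(2L)}{\tau}\le3\tau(|P|+L)\;.
\end{equation}

Some cut always survives, by $(*)$ with $A_i$ in place of $U$. Let $P_0$ be the first surviving cut, in a fixed order, that minimizes $|P_0\cap T|$, and let $m(U)=|P_0\cap T|\ge1$. Both $P_0$ and typicality depend only on $U\cap A_i$. Since $\sum_{m\ge1}2^{-m}=1$, there is an $m$ such that
\[
\Pr[\,U\text{ is typical and }m(U)=m\,]\ge2^{-m}/2\;.
\]
Given any such value of $U\cap A_i$, the set $U$ avoids all of $P_0\cap T$ with probability at least $2^{-m}$. In that case $i\notin\cl(T\cap U)$, and $(*)$ yields a vector $x(W,U,j)$ whose support $P$ is a surviving cut. This $P$ satisfies~\eqref{eq:core}, \eqref{eq:viol} and $|P\cap T|\ge m$.

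Thus each $U_a$ yields such a vector with probability at least $4^{-m}/2$. With probability at least $1-e^{-L/4}$ this happens for some $a\le L4^m$, and then~\eqref{eq:core} gives
\[
\log a\le\log L+|P\cap T|\log4\le6\tau(|P|+L)\;.
\]
By Markov's inequality, with probability at least $1/2$ at most $2e^{-L/4}n$ good vertices fail. Finally, $\tau+4/L+2e^{-L/4}\le\eps$.
\end{proof}

We can now define the objects over which the union bound is taken. They depend on the list, but not on the graph.

\begin{definition}[Certificate]\label{def:cert}
A set $\cP\subseteq[n]^2$ of size $s$ is a \emph{certificate} for $\mathbf U$ if it has the form $\{(i,l):i\in S,\ l\in P_i\}$, where $P_i\ni i$ is the support of $x(W^*,U_{a_i},j_i)$. Here $W^*$ is the row space of a matrix $R$ with independent rows over some field, $T$ is a set that determines $W^*$, and we require that
\begin{enumerate}
\item $\eps n\le|S|\le\rho s$;
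\item $R$ has at most $\rho s$ nonzero entries, of which at most $9\tau\rho s$ lie in the columns of $T$;
\item $\sum_{i\in S}\log a_i\le18\tau s$.
\end{enumerate}
\end{definition}

To obtain a certificate we need a light basis. The selection below is a variant of the submatrix lemma of~\cite{GRW16}, modified so that it retains a linear number of rows.

\begin{lemma}[Low minrank yields a certificate]\label{lem:cert}
Let $\mr(G)\le k$. With probability at least $1/2$ over $\mathbf U$, there is a certificate $\cP$ such that all but at most $(9\tau+\rho)|\cP|$ of its pairs are arcs of $G$.
\end{lemma}

\begin{proof}
Suppose that the conclusion of Lemma~\ref{lem:rows} holds. Sort the vectors $x_i$ by increasing $|P_i|$, and let $r(m)$ be the rank of the first $m$ of them. Choose $m^*\ge0$ to minimize $r(m)-\rho m$. The minimum is at most $k-\rho(1-\eps)n=-\eps\rho n$, so $m^*\ge\eps n$. Let $S$ index the first $m^*$ vectors, and put $s=\sum_{i\in S}|P_i|$. Select a basis $\{x_i:i\in B\}$ of their span $W^*$ greedily in the sorted order, and let $R$ have these vectors as its rows. By Lemma~\ref{lem:inherit}, $x_i=x(W^*,U_{a_i},j_i)$ for all $i\in S$.

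For $m\le m^*$ we have $r(m^*)-r(m)\le\rho(m^*-m)$. So $B$ contains at most a $\rho$ fraction of every final segment of $S$. Apply this to the segments $\{i\in S:|P_i|\ge w\}$ and sum over $w\geq1$. We find that the number $b$ of nonzero entries of $R$ is at most $\rho s$. Also $|B|\le\rho|S|$.

For $i\in S$, the vector $x_i$ is nonzero at $i$, so column $i$ of $R$ is nonzero. Hence $|S|\le b\le\rho s$. It follows that $|S|L\le2s$ and $|B|L\le2\rho s$. Summing~\eqref{eq:rows} over $B$ and over $S$ now gives
\[
\sum_{i\in B}|P_i\cap T|\le9\tau\rho s,\qquad
\sum_{i\in S}|P_i\cap A_i|\le9\tau s,\qquad
\sum_{i\in S}\log a_i\le18\tau s\;.
\]
So we have a certificate. Its non-arcs are the $|S|$ diagonal pairs and at most $9\tau s$ others.
\end{proof}

The last lemma counts certificates. Only the positions of the nonzero entries of $R$ contribute to the main term.

\begin{lemma}[Efficient encoding of certificates]\label{lem:count}
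The number of certificates of size $s$ is at most $\exp\big((1+o(1))\rho s\log n+o(s)\big)$, uniformly in $\mathbf U$ and $s$.
\end{lemma}

\begin{proof}
We may assume $\eps n\le\rho s$, so that $n=o(s)$. We specify a certificate in four steps.

\emph{The core and the support of $R$.} There are $2^n$ choices of $T$, and at most $n^3$ choices of the number $r$ of rows and the number $b$ of nonzero entries of $R$. Since $r\le b\le\rho s$, there are then at most $\binom{rn}{b}\le(en)^{\rho s}$ supports.

\emph{The names.} Let $\cA=\{(a_i,j_i):i\in S\}$, regarded as a set. We do not yet record which vertex uses which name. Since $\prod_{(a,j)\in\cA}a^{-2}\ge e^{-36\tau s}$, the number of choices of $\cA$ is at most
\[
e^{36\tau s}\prod_{j\in[n]}\prod_{a\ge1}(1+a^{-2})\le e^{36\tau s+2n}=e^{o(s)}\;.
\]

\emph{The supports of the named vectors.} Fix the above data. An \emph{outcome} $\gamma$ lists, for all $(a,j)\in\cA$, the basis $J_a=J(W^*,U_a)\ni j$ and the support $P_{a,j}$ of $x(W^*,U_a,j)$. We count the outcomes with $\sum|P_{a,j}|\le s$ that arise from some matrix $R$ with the given support, over some field. For each of them fix such a matrix $R_\gamma$.

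Let $X$ be the matrix that has a separate variable in each position of the given support, and zeros elsewhere. Let $J_a^{j\to l}$ be the list $J_a$ with $j$ replaced by $l$, and define
\[
g_\gamma=\prod_{(a,j)\in\cA}\ \prod_{l\in P_{a,j}}\det X[\cdot,J_a^{j\to l}]\;.
\]
By Cramer's rule, $l\in P_{a,j}$ if and only if $\det R_\gamma[\cdot,J_a^{j\to l}]\ne0$. Thus $g_\gamma(R_\gamma)\ne0$. Since $j\in P_{a,j}$, each $\det X[\cdot,J_a]$ is a factor of $g_\gamma$.

Suppose that $g_{\gamma'}(R_\gamma)\ne0$ for an outcome $\gamma'=(J'_a,P'_{a,j})$. Then each $J'_a\subseteq T$ is a column basis of $R_\gamma$, so it does not precede $J_a$ in the lexicographic order defined by $U_a$. If moreover $J'_a=J_a$ for all $a$, then $P'_{a,j}\subseteq P_{a,j}$ for all $(a,j)$. Now sort the outcomes by decreasing sum of the lexicographic positions of the $J_a$ among the $r$-subsets of $T$, and break ties by increasing $\sum|P_{a,j}|$. We have shown that $g_{\gamma'}(R_\gamma)\ne0$ only if $\gamma'=\gamma$ or $\gamma'$ comes before $\gamma$. So Lemma~\ref{lem:poly} applies.

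The polynomial $g_\gamma$ has at most $s$ factors, and each factor uses at most one column outside $T$. It therefore has degree at most $s$ in the variables outside $T$, of which there are at most $\rho s$. It has degree at most $rs\le n^3$ in the variables in $T$, of which there are at most $9\tau\rho s$. Its norm is at most $(n!)^s$. Hence the logarithm of the number of outcomes is
\[
O\big(\rho s\log L+\tau\rho s\log n+\log n\big)=o(s)+o(\rho s\log n)\;.
\]

\emph{The assignment of names to vertices.} It remains to specify $\{(i,a_i,j_i):i\in S\}$. This is a subset, of size at most $\rho s$, of $\{(l,a,j):(a,j)\in\cA,\ l\in P_{a,j}\}$, which has size at most $s$. There are at most $(e/\rho)^{\rho s}=e^{o(s)}$ choices, and $\cP$ is then determined.
\end{proof}

The lower bound follows by a union bound.

\begin{theorem}\label{thm:lower}
Let $n^{-o(1)}\le p\le1-\Omega(1)$, and fix $\delta>0$. Then
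\[
\Pr\Big[\mr(\cG_{n,p})\le\frac{n\log(1/p)}{(1+\delta)\log n}\Big]\le n^{-\Omega(n)}
\quad\text{and}\quad
\Pr\Big[\mr(\cG^-_{n,p})\le\frac{n\log(1/p)}{2(1+\delta)\log n}\Big]\le n^{-\Omega(n)}\;.
\]
\end{theorem}

\begin{proof}
Let $\sigma=1$ in the directed model and $\sigma=2$ in the undirected model, and set $L=(1+\delta)\sigma\log n/\beta$. We have $\beta=\Omega(1)$, $L\to\infty$ and $L=O(\log n)$. Choose $\eps$ so that $(1+\delta)(1-2\eps)>1$. Then $\rho\log n=(1-\eta)\beta/\sigma$ for a constant $\eta>0$.

Fix the list $\mathbf U$. Any $m$ given pairs are all arcs with probability at most $p^{m/\sigma}$. A set of size $s$ has $e^{o(s)}$ subsets of size at most $(9\tau+\rho)s$. So a given certificate of size $s$ meets the conclusion of Lemma~\ref{lem:cert} with probability at most $\exp(-(1-o(1))\beta s/\sigma)$. Every certificate has $s\ge\eps nL/2$. By Lemma~\ref{lem:count}, the probability that some certificate meets that conclusion is at most
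\[
\sum_{s\ge\eps nL/2}\exp\big(-(\eta-o(1))\beta s/\sigma\big)=n^{-\Omega(n)}\;.
\]
Now choose $\mathbf U$ at random, independently of $G$. By Lemma~\ref{lem:cert}, $\Pr[\mr(G)\le n/L]$ is at most twice this bound.
\end{proof}

\subsection{Edge probabilities close to $1$}\label{sec:dense}

If $I$ indexes a row basis of a matrix $M$ and $J$ indexes a column basis, then $M[I,J]$ is invertible and
\begin{equation}\label{eq:skeleton}
M=M[\cdot,J]\,M[I,J]^{-1}M[I,\cdot]\;.
\end{equation}
This standard identity underlies the encoding in~\cite{GRW16}. We shall use it with \emph{common bases}, that is, index sets that give both a row basis and a column basis. We find them with Edmonds' matroid intersection theorem~\cite{Edm70}: if $r_1,r_2$ are the rank functions of two matroids on a finite set $S$, and $y\in\R_{\ge0}^S$ satisfies $\sum_{i\in A}y_i\le\min\{r_1(A),r_2(A)\}$ for all $A\subseteq S$, then $y$ is a convex combination of indicator vectors of sets that are independent in both matroids.

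\begin{lemma}[Three light common bases]\label{lem:three}
Let $0<\eps<1$, and let $M$ be an $n\times n$ matrix with nonzero diagonal and rank at most $n/L$. There is a nonempty set $S$ such that $M[S,S]$, of rank $r$ say, has common bases $B,B',B''$ with the following properties. Let $H=\{(i,j)\in S^2:M_{ij}\ne0\text{ or }M_{ji}\ne0\}$ and $h=|H|$. Then
\[
L\le rL\le|S|\le|H\cap(B\times S)|\le(1+\eps)h/L\;,
\]
and $M[B'',B]$, $M[B'',B']$ and $M[B,B']$ have at most $6h/(\eps L^2)$ nonzero entries in total.
\end{lemma}

\begin{proof}
Choose a nonempty $S$ that minimizes $y=\rk(M[S,S])/|S|$. Then $0<y\le1/L$. For $A\subseteq S$, both $M[A,S]$ and $M[S,A]$ have rank at least $\rk(M[A,A])\ge y|A|$. Apply Edmonds' theorem to the row and column matroids of $M[S,S]$ and the constant vector $y$. We get a random common independent set $B$ that contains each index with probability $y$. Its expected size is $r$, so it is always a common basis. Let $B'$ and $B''$ be independent copies of $B$.

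The expectation of $|H\cap(B\times S)|$ is $yh\le h/L$. By independence, the expected number of nonzero entries in the three submatrices is at most $3y^2h\le3h/L^2$. By Markov's inequality, the two claimed upper bounds fail with total probability at most $1/(1+\eps)+\eps/2<1$. Finally, each column of $M[S,S]$ is nonzero, so it has a nonzero entry in a row of $B$. Hence $|S|\le|H\cap(B\times S)|$.
\end{proof}

The point of having three bases is that two applications of~\eqref{eq:skeleton} give
\begin{equation}\label{eq:five}
M[S,S]=M[S,B]\cdot M[B'',B]^{-1}\,M[B'',B']\,M[B,B']^{-1}\cdot M[B,S]\;.
\end{equation}
The two outer factors are supported on the same set of positions, up to transposition. The three inner factors account for the high degree, but have very few nonzero entries.

\begin{theorem}\label{thm:dense}
Let $p\ge1/2$ with $d=n(1-p)\to\infty$, and fix $\delta>0$. With high probability, both $G=\cG_{n,p}$ and $G=\cG^-_{n,p}$ satisfy
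\[
\mr(G)>\frac{n\log(1/p)}{(2+\delta)\log d}\;.
\]
\end{theorem}

\begin{proof}
Put $L=(2+\delta)\log d/\beta$ and $k=n/L$. Then $L\to\infty$, and $k\le d$ because $\beta\le2(1-p)$. Fix $\eps>0$ so small that $(1-2\eps)(1+\delta/2)\ge1+3\eps$. For an integer $h\ge L^2/2$, write $\Lambda=(h/L)\log d$. Note that $\beta h=(2+\delta)\Lambda$. Also $h\le2(h/L)^2$ and $h/L\to\infty$, so $\log h=o(\Lambda)$. All estimates below are uniform in $h$.

\emph{Templates.} An \emph{$h$-template} consists of an integer $1\le r\le k$, a set $Q\subseteq[r]\times[n]$ with $rL\le|Q|\le(1+\eps)h/L$, and sets $Q_1,Q_2,Q_3\subseteq[r]^2$ of total size at most $6h/(\eps L^2)$. It defines the $n\times n$ matrix of integer polynomials
\[
\Phi=X_1^{\top}\,\adj(Z_1)\,Z_2\,\adj(Z_3)\,X_2\;.
\]
Here $X_1,X_2$ have separate variables on $Q$, each $Z_a$ has separate variables on $Q_a$, and all other entries are zero. If $|Q|=t$, then $\binom{rn}{t}\le(ern/t)^t\le(ek)^t$. So the number of $h$-templates is at most
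\begin{equation}\label{eq:templates}
h^2\,(ek)^{(1+\eps)h/L}\,(3k^2+1)^{6h/(\eps L^2)}\le e^{(1+\eps+o(1))\Lambda}\;.
\end{equation}

Suppose that $\mr(G)\le k$, and apply Lemma~\ref{lem:three} to a representing matrix $M$ of rank at most $k$. Its inequalities give $h\ge L^2/2$ and $|S|\le2h/L$. By~\eqref{eq:five}, some $h$-template has an evaluation of $\Phi$ that is a nonzero multiple of $M[S,S]$, padded with zeros.

\emph{Double sampling.} A \emph{slot} is a potential arc in the directed model, and a potential edge in the undirected model. Place in each slot an independent Poisson number of balls, with mean $\beta/\eps$. Color each ball red with probability $\eps$ and blue otherwise, independently. Let $G$ consist of the slots with no red ball. Then $G$ has the required distribution, and the numbers of blue balls are independent of $G$.

An evaluation of $\Phi$ \emph{covers} the slots of its nonzero off-diagonal entries. Let $\mathcal E$ be the event that, for some $h\ge L^2/2$, some evaluation of some $h$-template over some field has the following property: the slots it covers contain only blue balls, and the number of these balls is between $(1-2\eps)\beta h/(2\eps)$ and $2\beta h/\eps$.

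Condition on a graph $G$ with $\mr(G)\le k$, and fix the evaluation found above. It covers between $(h-|S|)/2\ge(1-2/L)h/2$ and $h$ slots, and none of them has a red ball. The number of blue balls in these slots is Poisson, with mean $(1-\eps)\beta/\eps$ per slot. The total mean tends to infinity, so by Chebyshev's inequality $\mathcal E$ holds with conditional probability at least $1/2$. Thus $\Pr[\mr(G)\le k]\le2\Pr[\mathcal E]$.

\emph{Counting patterns.} Now condition on the locations of the balls, but not on their colors, and fix an $h$-template. The \emph{pattern} of an evaluation is the set of its nonzero off-diagonal positions whose slots contain a ball. The pattern determines which balls are covered. Only patterns of size at most $D=\lfloor4\beta h/\eps\rfloor=O(\Lambda)$ are relevant to $\mathcal E$.

Sort these patterns by increasing size, and associate with each the product of the corresponding entries of $\Phi$. At an evaluation with a given pattern, the product for that pattern is nonzero. The product for any later pattern vanishes, since a later pattern is not a subset of the given one. So Lemma~\ref{lem:poly} applies. The products have degree at most $2D$ in the at most $4h/L$ variables of $X_1,X_2$. They have degree at most $2kD$ in the at most $6h/(\eps L^2)$ variables of $Z_1,Z_2,Z_3$. Their norm is at most $(r\cdot r!)^{2D}$, where $r\le h$. The logarithm of the number of relevant patterns is therefore
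\begin{equation}\label{eq:patterns}
O\Big(\frac hL\log\log d+\frac h{L^2}\log(kL\log d)+\log(h\log d)\Big)=o(\Lambda)\;.
\end{equation}

Any $m\ge(1-2\eps)\beta h/(2\eps)$ given balls are all blue with probability
\[
(1-\eps)^m\le e^{-(1-2\eps)\beta h/2}\le e^{-(1+3\eps)\Lambda}\;.
\]
Combining this with~\eqref{eq:templates} and~\eqref{eq:patterns}, we obtain
\[
\Pr[\mathcal E]\le\sum_{h\ge L^2/2}e^{-\eps(h/L)\log d}\le\Big(1+\frac L{\eps\log d}\Big)\,d^{-\eps L/2}=o(1)\;.\qedhere
\]
\end{proof}

\subsection{Tightness of Theorems~\ref{thm:lower} and~\ref{thm:dense}}

The matching upper bounds come from clique covering and are known. A partition into cliques gives a representing matrix with one all-ones block per clique, so $\mrk_\F(G)\le\chi(\bar G)$ over every field. For $G=\cG^-_{n,p}$ with $p\ge n^{-o(1)}$ and $n(1-p)\to\infty$, with high probability
\begin{equation}\label{eq:chi}
\chi(\bar G)\le(1+o(1))\frac{n\log(1/p)}{2\log(n(1-p))}\;.
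\end{equation}
By passing to subsequences, it suffices to check this when $p\to1$ and when $p\le1-\Omega(1)$. The first case is \L uczak's theorem~\cite{Luc91} that $\chi(\cG^-_{n,d/n})=(1+o(1))\,d/(2\log d)$ with high probability when $d\to\infty$ and $d=o(n)$.

In the second case, \eqref{eq:chi} is due to Bollob\'as~\cite{Bol88} for constant $p$. We recall the standard argument in order to include $p\to0$. Fix a small $\eps>0$, and let $w=\lfloor2(1-\eps)\log n/\beta\rfloor$ and $m=\lceil n/\log^2n\rceil$. Then $w\to\infty$ and $w=O(\log n)$. By Janson's inequality~\cite[Theorem~2.18]{JLR00}, a given set of $m$ vertices contains no $w$-clique with probability at most $e^{-1/\Delta}$, where
\[
\Delta=\sum_{j=2}^w\Big(\frac{w^2}m\Big)^jp^{-\binom j2}\le\sum_{j=2}^w\big(n^{-1+o(1)+(1-\eps)j/w}\big)^j\le n^{-3/2}\;.
\]
For the last step, treat $j\le w/10$ and $j>w/10$ separately. So with high probability every set of $m$ vertices contains a $w$-clique. Removing such cliques greedily gives $\chi(\bar G)\le n/w+m$, which proves~\eqref{eq:chi}.

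In $\cG_{n,p}$, the pairs joined in both directions form a copy of $\cG^-_{n,p^2}$. So the directed model satisfies~\eqref{eq:chi} with twice the right-hand side. Together with Theorems~\ref{thm:lower} and~\ref{thm:dense}, and again passing to subsequences, this gives our main result.

\begin{corollary}\label{cor:main}
Let $p\ge n^{-o(1)}$ with $n(1-p)\to\infty$, and put $\kappa=n\log(1/p)/\log(n(1-p))$. With high probability, the following hold for all fields $\F$ simultaneously.
\begin{enumerate}
\item $\mrk_\F(\cG^-_{n,p})=(\frac12+o(1))\,\kappa$.
\item If $p\le1-\Omega(1)$, then $\mrk_\F(\cG_{n,p})=(1+o(1))\,\kappa$.
\item In all cases, $(\frac12-o(1))\,\kappa\le\mrk_\F(\cG_{n,p})\le(1+o(1))\,\kappa$.
\end{enumerate}
In items 1 and 2, the minrank is asymptotically equal to the clique cover number.
\end{corollary}

\end{document}
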